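\documentclass[preprint,1p,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newdefinition{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\begin{frontmatter}

\title{Time encoding at the Nyquist rate: optimal invertibility conditions on shift-invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A time encoding machine represents a signal by a sequence of firing times. Gontier and Vetterli proved that such a machine is invertible on a shift-invariant subspace when every gap between firing times is below a number $\tau$ determined by the generator. For continuous generators with summable decay, we identify the exact threshold for crossing machines. Under mild regularity, it is strictly larger than $\tau$ unless the space contains a sinusoid. Our main theorem then characterizes the generators for which long gaps do no harm, so that every average firing rate above one is sufficient. This happens if and only if no nonzero $N$-periodic signal has more than $N$ zeros per period. We verify this condition for every totally positive generator that is not of finite type. In particular, Beurling's sampling theorem holds for all totally positive generators of infinite type.
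\end{abstract}

\end{frontmatter}

\section{Introduction}

A signal can be measured by asking for its values at given times, or by asking when it reaches given values. Devices of the second kind are called time encoding machines (TEMs). Lazar and T\'oth \cite{LT} showed how to decode them for band-limited inputs. Gontier and Vetterli \cite{GV} treated the space spanned by the integer shifts of a generator $\lambda\in H^1(\R)$. Their main theorem says that a crossing TEM is invertible, by a geometrically convergent iteration, if the gaps between its firing times are at most $T$, where
\begin{equation}\label{eq:tau}
T<\tau:=\pi\inf_\omega\frac{G_\lambda(\omega)}{G_{\lambda'}(\omega)},\qquad
G_\lambda(\omega)^2=\sum_{k\in\Z}|\hat\lambda(\omega+2k\pi)|^2 .
\end{equation}

A signal in such a space has one coefficient per unit of time. One would therefore like to replace $\tau$ by $1$, and the largest gap by the average gap. The first improvement is known for B-splines \cite{AG}, exponential B-splines \cite{KS}, totally positive functions of finite type \cite{GS} and the Meyer scaling function \cite{SR}. For all continuous integrable totally positive functions, it follows from the recent Kadets-type theorem of de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska and Taylor \cite{DGLST}.

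The second improvement is an analogue of Beurling's theorem for band-limited functions, and much less is known about it. Gr\"ochenig, Romero and St\"ockler proved it for a Gaussian convolved with finitely many one-sided exponentials \cite{GRS}, and for the hyperbolic secant \cite{GRS2}. Further families of secant type and ratios of exponential polynomials are studied in \cite{BB,UZ}. These proofs use the complex-analytic form of the generator. The totally positive generators of infinite type were left open in \cite{GRS}, and \cite{DGLST} covers only sets with a point in each of a sequence of consecutive intervals of length less than one. In a different direction, Naaman, Kvich and Eldar \cite{NKE} lower the firing rate by placing a prefilter and a mixer in front of the encoder.

The purpose of this paper is to determine when each improvement holds, for arbitrary continuous generators with summable decay. For the largest gap, Theorems \ref{th:gap} and \ref{th:strict} give the exact threshold and show that \eqref{eq:tau} is optimal only in a rigid situation. For the average gap, our main result, Theorem \ref{th:main}, gives a necessary and sufficient condition: \emph{every firing rate above one suffices if and only if nonzero $N$-periodic signals have at most $N$ zeros per period}. Theorem \ref{th:tp} checks this condition for all totally positive generators outside the finite type, where it fails. The proof uses no complex function theory. It compares the firing times with a periodic interpolation set, by moving the nodes one at a time.

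The paper is organized as follows. Sections \ref{sec:tem} and \ref{sec:siss} describe the machines and the spaces. Section \ref{sec:gap} treats the largest gap. Section \ref{sec:per} develops the periodic tools, and Section \ref{sec:main} contains the main theorem and its application to total positivity. Section \ref{sec:future} discusses what remains open.

\section{Time Encoding Machines}\label{sec:tem}

\subsection{Crossing and integrate-and-fire TEMs}

We use the definitions of \cite{GV}. All sequences of times $\{t_n\}_{n\in\Z}$ are strictly increasing, with $t_n\to\pm\infty$ as $n\to\pm\infty$.

\begin{definition}
A TEM assigns a sequence of times to each function $f$ of a given set, using continuous test functions $\Phi_n$ which are determined by $\{t_i\}_{i<n}$. In a \emph{crossing TEM} (C-TEM), $t_n$ is the first $t>t_{n-1}$ with $f(t)=\Phi_n(t)$. In an \emph{integrate-and-fire TEM} (IF-TEM), it is the first $t>t_{n-1}$ with $\int_{t_{n-1}}^tf=\Phi_n(t)$. The TEM is \emph{invertible} if distinct inputs have distinct outputs.
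\end{definition}

Put $s_n=(t_{n-1}+t_n)/2$. From the output, the decoder can compute the step function
\[
Qf=\sum_n f(t_n)\,\mathbf 1_{[s_n,s_{n+1})}
\qquad\text{or}\qquad
Qf=\sum_n\Big(\frac1{t_{n+1}-t_n}\int_{t_n}^{t_{n+1}}f\Big)\mathbf 1_{[t_n,t_{n+1})},
\]
for a C-TEM or an IF-TEM respectively. For a fixed sequence, $Q$ is linear. If two inputs $f_1,f_2$ have the same output, then $Q(f_1-f_2)=0$.

\subsection{Density and firing rate}

\begin{definition}
A sequence is \emph{$T$-dense} if $t_{n+1}-t_n\le T$ for all $n$. It belongs to the class $\cS(T,m,\delta)$, where $m\ge1$ and $\delta>0$, if
\[
t_{n+m}-t_n\le mT\quad\text{and}\quad t_{n+1}-t_n\ge\delta\qquad\text{for all }n .
\]
It is \emph{fast} if $|n|-|t_n|\to+\infty$ as $|n|\to\infty$. A TEM is $T$-dense, or fast, if all its outputs are.
\end{definition}

Being fast is unaffected by translation or by a shift of the index. It holds whenever $\limsup_{|n|\to\infty}t_n/n<1$, and it allows unbounded gaps. For $T<1$, the $T$-dense sequences and the members of $\cS(T,m,\delta)$ are fast. A sequence is \emph{separated} if $\inf(t_{n+1}-t_n)>0$. A separated sequence lies in some $\cS(T,m,\delta)$ with $T<1$ exactly when its lower Beurling density
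\[
D^-=\liminf_{r\to\infty}\ \inf_{x\in\R}\ \frac{\#\{n:t_n\in[x,x+r]\}}{r}
\]
is larger than $1$.

The following construction will give our converse statements.

\begin{lemma}\label{le:ramp}
Let $\mathcal B$ be a set of continuous functions bounded by $1$ which contains $0$ and a function $h\neq0$. Suppose that $h$ vanishes on a sequence with $x_{n+1}-x_n>2\eta>0$. Then there is a non-invertible C-TEM on $\mathcal B$ whose outputs satisfy $|t_n-x_n|<\eta$.
\end{lemma}

\begin{proof}
Let $\Phi_n(t)=3(t-x_n)/\eta-|h(t)|$. For $f\in\mathcal B$, the first solution $t_n$ of $f=\Phi_n$ lies in $(x_n-\eta,x_n+\eta)$. These intervals are disjoint, so $t_{n-1}$ determines $\Phi_n$. We have $\Phi_n<\min(0,h)$ on $(-\infty,x_n)$ and $\Phi_n(x_n)=0$. Hence both $0$ and $h$ have the output $\{x_n\}$.
\end{proof}

\section{Non-Uniform Sampling and Shift-Invariant Subspaces}\label{sec:siss}

Throughout the paper, a \emph{generator} is a real continuous function $\lambda$ such that
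\begin{equation}\label{eq:W}
\sum_{k\in\Z}e_k<\infty,\quad\text{where } e_k=\max_{[k,k+1]}|\lambda|,\qquad\text{and}\qquad \inf_\omega G_\lambda(\omega)>0 .
\end{equation}
Here $\hat\lambda(\omega)=\int\lambda(t)e^{-i\omega t}dt$. Unlike \cite{GV}, we require no derivative. We do require some decay, which excludes the cardinal sine. For a real sequence $c$ we write
\[
f_c=\sum_kc_k\lambda(\cdot-k),\qquad V^p(\lambda)=\{f_c:c\in\ell^p\},\quad p=2,\infty .
\]
The elements of $V^\infty(\lambda)$ are called \emph{signals}. The norms $\|f_c\|_{L^p}$ and $\|c\|_{\ell^p}$ are equivalent. Given the first condition in \eqref{eq:W}, the second one is equivalent to the injectivity of $c\mapsto f_c$ on $\ell^\infty$; see \cite[Theorem 2.1]{GRS}.

If $c^j$ is bounded in $\ell^\infty$ and converges coordinatewise to $c$, then $f_{c^j}\to f_c$ locally uniformly. In particular, if $\|c^j\|_\infty=1$, suitable integer translates of the $f_{c^j}$ have a subsequence converging to a \emph{nonzero} signal: translate so that $|c^j_0|\ge1/2$.

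We also use Beurling's weak limits of sets. Any sequence of closed sets $X^j\subset\R$ has a subsequence converging to a closed set $Y$. This means that each point of $Y$ is a limit of points $x^j\in X^j$, and that every cluster point of such points is in $Y$. If $X^j$ is $T_j$-dense and $T_j\to T$, then $Y$ meets every closed interval of length $T$. When $T>0$, it then contains a $T$-dense sequence. Indeed, take $y_{n+1}=\max(Y\cap(y_n,y_n+T])$, which gives $y_{n+2}>y_n+T$, and proceed likewise to the left.

\begin{definition}
A family of sequences is \emph{stable}, for C-TEMs or for IF-TEMs, if there are $0<a\le b$ such that, for every sequence of the family,
\begin{equation}\label{eq:frame}
a\|f\|_{L^2}^2\le\|Qf\|_{L^2}^2\le b\|f\|_{L^2}^2,\qquad f\in V^2(\lambda).
\end{equation}
\end{definition}

Stability yields a decoder. Let $Q^*$ be the adjoint of $Q:V^2(\lambda)\to L^2$. The usual frame algorithm
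\begin{equation}\label{eq:algo}
f_0=0,\qquad f_{k+1}=f_k+\frac2{a+b}\,Q^*(Qf-Qf_k)
\end{equation}
uses only the output of the machine. Since $a\le Q^*Q\le b$, it satisfies
\[
\|f-f_k\|_{L^2}\le\Big(\frac{b-a}{b+a}\Big)^k\|f\|_{L^2}.
\]

\section{Time Encoding Machines on Shift-Invariant Subspaces}\label{sec:gap}

\subsection{General analysis}

We first reduce stability to a question about zeros. The principle is due to Beurling, and \cite[Theorem 3.1]{GRS} establishes it for point samples on one relatively separated set, using a localization lemma of Sj\"ostrand \cite{Sj}. We need uniform constants, clustered times and averages, so we give a proof along the same lines. Write $\|u\|_*=\sup_{p\in\Z}\|u\|_{L^2[p,p+1]}$.

\begin{lemma}\label{le:loc}
Consider a family of $T_0$-dense sequences, and either form of $Q$.
\begin{itemize}
\item[(a)] If there is a constant $K$ such that $\|c\|_\infty\le K\|Qf_c\|_*$ for all $c\in\ell^\infty$ and all sequences of the family, then the family is stable.
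\item[(b)] If $Qf=0$ for a nonzero signal $f$, then \eqref{eq:frame} fails for that sequence.
\end{itemize}
\end{lemma}

\begin{proof}
The value $Qf(t)$ is an average of $f$ against a probability measure on $[t-T_0,t+T_0]$. Hence, for $t\in[p,p+1)$,
\[
Qf_c(t)=\sum_lq_l(t)c_{p-l},\qquad |q_l(t)|\le\bar e_l:=\sum_{|i-l|\le T_0+1}e_i .
\]
Since $\bar e\in\ell^1$, this gives the upper bound in \eqref{eq:frame}.

Let $R\ge1$ be an integer. Let $\chi_j$ be equal to $1$ on $[j-R,j+R]$, to $0$ outside $[j-2R,j+2R]$, and affine in between. Put $\epsilon_l=\bar e_l\min(1,|l|/R)$ and $\epsilon=\sum_l\epsilon_l$, so that $\epsilon\to0$ as $R\to\infty$. For $t\in[p,p+1)$,
\begin{equation}\label{eq:comm}
|Qf_{\chi_jc}(t)-\chi_j(p)Qf_c(t)|\le\sum_l\epsilon_l\big(\mathbf 1_{|p-l-j|\le2R}+\mathbf 1_{|p-j|\le2R}\big)|c_{p-l}| .
\end{equation}

(a) For $c\in\ell^2$, put $c^*_j=\max_{|k-j|\le R}|c_k|$ and $c_j^{**}=c^*_{j-R}+c^*_{j+R}$. The hypothesis applied to $\chi_jc$ gives
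\[
c_j^*\le K\|Qf_c\|_{L^2[j-2R,\,j+2R+1]}+K\sum_l\epsilon_l(c^{**}_j+c^{**}_{j-l}).
\]
Taking $\ell^2$ norms in $j$, we get $\|c^*\|_2\le K\sqrt{4R+1}\,\|Qf_c\|_{L^2}+4K\epsilon\|c^*\|_2$. Choose $R$ with $8K\epsilon\le1$, and use $\|c\|_2\le\|c^*\|_2<\infty$.

(b) Write $f=f_c$ and $\kappa=\sup_j\|c\|_{\ell^2[j-R,j+R]}>0$. Choose $j$ with $\|\chi_jc\|_2\ge\kappa/2$. By \eqref{eq:comm}, $\|Qf_{\chi_jc}\|_{L^2}\le4\epsilon\kappa\le8\epsilon\|\chi_jc\|_2$. Let $R\to\infty$.
\end{proof}

\begin{lemma}\label{le:limit}
Let $\cS$ be the family of all $T$-dense sequences, or a class $\cS(T,m,\delta)$. If $\cS$ is not stable, then $Qf=0$ for some sequence in $\cS$ and some nonzero signal $f$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:loc}(a), there are $X^j\in\cS$ and $\|c^j\|_\infty=1$ with $\|Q^jf_{c^j}\|_*\to0$. After integer translations and extraction, $f_{c^j}\to f\ne0$ locally uniformly, and $X^j\to Y$. Then $Q^jf\to0$ in $L^2_{\rm loc}$, and $Y$ contains a sequence of $\cS$.

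In the crossing case, let $y\in Y$ and $\eta>0$. For large $j$, the values of $Q^jf$ on $[y-\eta,y+\eta]$ are values of $f$ on $[y-3\eta,y+3\eta]$. By continuity, this forces $f(y)=0$.

In the integrate-and-fire case, $f$ and $Q^jf$ have the same integral between any two points of $X^j$. Hence the integral of $f$ between any two points of $Y$ is zero.
\end{proof}

\subsection{The optimal density for invertibility}

We define
\[
\tau^*=\inf\{T>0:\ \text{some nonzero signal vanishes on a $T$-dense sequence}\}.
\]

\begin{theorem}\label{th:gap}
For every generator, $0<\tau^*\le1$ and the infimum is attained. Moreover:
\begin{itemize}
\item[(a)] The $T$-dense sequences are stable for C-TEMs if and only if $T<\tau^*$.
\item[(b)] If $T<\tau^*$, every $T$-dense C-TEM on a subset of $V^\infty(\lambda)$ is invertible, and \eqref{eq:algo} recovers its inputs from $V^2(\lambda)$.
\item[(c)] If $T>\tau^*$, some $T$-dense C-TEM on the unit ball of $V^\infty(\lambda)$ is not invertible.
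\end{itemize}
\end{theorem}

\begin{proof}
The signal with coefficients $(-1)^k$ satisfies $f(t+1)=-f(t)$. It therefore vanishes on a translate of $\Z$, and $\tau^*\le1$. Take normalized signals vanishing on $T_j$-dense sequences, with $T_j\to\tau^*$. By Section \ref{sec:siss}, we obtain a nonzero signal $h$ whose zero set meets every closed interval of length $\tau^*$. Thus $\tau^*>0$ and the infimum is attained.

Part (a) now follows from Lemmas \ref{le:loc}(b) and \ref{le:limit}. Part (b) follows from (a) and the definition of $\tau^*$. For (c), choose zeros $x_n$ of $h$ with $3\eta\le x_{n+1}-x_n\le\tau^*+3\eta$, where $5\eta=T-\tau^*$, and apply Lemma \ref{le:ramp}.
\end{proof}

\subsection{Comparison with the bound of Gontier and Vetterli}

Suppose that $\lambda\in H^1$ and $\tau>0$. It is shown in \cite[Section 4.1]{GV} that, for $f\in V^2(\lambda)$ and crossing samples on a $T$-dense sequence,
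\begin{equation}\label{eq:GV}
\|f'\|_{L^2}\le\frac\pi\tau\|f\|_{L^2},\qquad\|f-Qf\|_{L^2}\le\frac T\tau\|f\|_{L^2}.
\end{equation}
The second inequality gives stability for $T<\tau$, so $\tau\le\tau^*$. Equality is exceptional.

\begin{theorem}\label{th:strict}
Let $\lambda$ be a generator of class $C^1$ with
\[
\sum_k(1+|k|)\max_{[k,k+1]}(|\lambda|+|\lambda'|)<\infty .
\]
Then $\tau^*>\tau$, unless $V^\infty(\lambda)$ contains $\sin(\pi(t-x)/\tau)$ for some $x$, in which case $\tau^*=\tau$.
\end{theorem}

\begin{proof}
Such a sinusoid has $\tau$-dense zeros, which gives the last assertion. Conversely, suppose that $\tau^*=\tau$. Let $f=f_c\ne0$ vanish on a $\tau$-dense sequence $\{t_n\}$, and put $I_n=[t_n,t_{n+1}]$. Define
\[
\cE_I(h)=\int_I\big(h'^2-(\pi/\tau)^2h^2\big).
\]
If $|I|\le\tau$ and $h$ vanishes at both ends of $I$, Wirtinger's inequality gives $\cE_I(h)\ge0$. Equality holds only if $h=0$ on $I$, or if $|I|=\tau$ and $h$ is one arch of a sinusoid.

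Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $h_R=\chi(\cdot/R)f$ and $f_R=\sum_k\chi(k/R)c_k\lambda(\cdot-k)$. For fixed $l$, the function $\chi(t/R)-\chi((\lfloor t\rfloor-l)/R)$ is $O((1+|l|)/R)$ and is supported on a set of measure $O(R)$. Summing over $l$ gives $\|h_R-f_R\|_{H^1}=O(R^{-1/2})$. Also $\|h_R\|_{H^1}=O(R^{1/2})$, and this norm is $o(R^{1/2})$ if $c_k\to0$.

By \eqref{eq:GV}, $\cE_\R(f_R)\le0$. Hence $\cE_\R(h_R)\le O(1)$, and $\cE_\R(h_R)\le o(1)$ if $c_k\to0$. Every $\cE_{I_n}(h_R)$ is nonnegative, and it equals $\cE_{I_n}(f)$ when $I_n\subset[-R,R]$. Therefore $\sum_n\cE_{I_n}(f)$ is finite, and it is zero if $c_k\to0$.

If $c_k\not\to0$, choose $|k_j|\to\infty$ with $\inf|c_{k_j}|>0$. Along a subsequence, $f(\cdot+k_j)$ converges in $C^1_{\rm loc}$ to a nonzero signal, and $\{t_n-k_j\}_n$ converges to a set $Y$ of zeros of that signal. Since the tails of the series tend to zero, $\cE_{[y,y']}$ vanishes on the limit signal for all $y<y'$ in $Y$.

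In both cases we obtain a nonzero $C^1$ signal and a $\tau$-dense sequence of its zeros such that, between consecutive points, the signal is zero or an arch of length $\tau$. An arch has nonzero slopes at its ends. Matching derivatives shows that the signal is a single sinusoid.
\end{proof}

\section{Periodic case}\label{sec:per}

\subsection{Chebyshev generators}

Let $V_N$ be the space of $N$-periodic signals. It consists of the $f_c$ with $N$-periodic $c$, and it has dimension $N$. We regard its elements as functions on the circle $\R/N\Z$.

\begin{definition}
A generator is a \emph{Chebyshev generator} if, for every $N\ge1$, each nonzero element of $V_N$ has at most $N$ zeros on $\R/N\Z$.
\end{definition}

We assume this property throughout the present section. The first lemma uses the classical device of splitting the zeros at which a function keeps its sign; see \cite[Chapter I]{KSt}.

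\begin{lemma}\label{le:haar}
Let $N\ge3$ be odd. A nonzero $f\in V_N$ has at most $N-1$ zeros, so interpolation in $V_N$ at any $N$ points of the circle is uniquely solvable. If $f$ has $N-1$ zeros, it changes sign at each of them.
\end{lemma}

\begin{proof}
The elements of $V_N$ have no common zero $x$. Otherwise they would all vanish on $x+\Z$, and since $N\ge2$, a nonzero one could be given a further zero.

Suppose that $f\neq0$ has $N$ zeros. Choose $u\in V_N$ which vanishes at none of them, and choose one point between each two consecutive zeros. This gives $2N$ points on the circle. For small $\epsilon>0$, each of the $2N$ pairs of adjacent points carries a sign change of exactly one of $f+\epsilon u$ and $f-\epsilon u$. Both functions have an even number of such changes. Since $N$ is odd, one of them has at least $N+1$, which is impossible.

Finally, suppose that $f$ has $N-1$ zeros and is, say, positive on both sides of one of them. Take $u$ equal to $-1$ there and to $0$ at the other zeros. Then $f+\epsilon u$ has at least $N$ zeros, again a contradiction.
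\end{proof}

\subsection{Periodic interpolation sets}

We now pass from periodic signals to all signals, for nodes at the critical density.

\begin{lemma}\label{le:cis}
Let $P\ge3$ be odd, and let $X=\{x_j\}$ be a sequence of times with $x_{j+P}=x_j+P$. After an arbitrarily small perturbation of $X$ which preserves this relation, there are functions $L_j$ such that
\begin{equation}\label{eq:card}
f(t)=\sum_{j\in\Z}f(x_j)L_j(t),\qquad\sum_{j\in\Z}|L_j(t)|<\infty,
\end{equation}
for every signal $f$ and every $t\in\R$.
\end{lemma}

\begin{proof}
For $\theta\in\R$ and $1\le k\le P$, put
\[
b_{k,\theta}(t)=\sum_{l\in\Z}e^{il\theta}\lambda(t-k-lP),\qquad M(\theta)=\big(b_{k,\theta}(x_j)\big)_{1\le j,k\le P}.
\]
The $b_{k,\theta}$ form a basis of a complex space $B_\theta$, whose elements satisfy $h(t+P)=e^{i\theta}h(t)$. The map $c\mapsto(f_c(x_j))_j$ is a block convolution with summable blocks and with symbol $M$. If every $M(\theta)$ is invertible, Wiener's lemma shows that the inverse of this map is a summable block convolution, and \eqref{eq:card} follows. We prove the invertibility in three steps.

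\emph{Step 1: $\theta=0$ and $\theta=\pi$.} The matrix $M(0)$ is invertible by Lemma \ref{le:haar}. The real elements of $B_\pi$ form a $P$-dimensional subspace of $V_{2P}$, so the nonzero ones have finitely many zeros per period. Choose $x_1,\dots,x_P$ successively, near their given positions, so that each lowers the dimension of the subspace vanishing at the previous ones. Then $M(\pi)$ is invertible. As $P$ is odd, there is a signal $u\in B_\pi$ with $u(x_j)=(-1)^j$ for all $j\in\Z$.

\emph{Step 2: rational $\theta/\pi$.} Suppose that $\theta\notin\pi\Z$ and that $M(\theta)$ is singular. Then some nonzero $h\in B_\theta$ vanishes on $X$. Its real and imaginary parts are linearly independent, because $e^{i\theta}$ is not real. If $e^{iq\theta}=1$ for some integer $q\ge1$, they span a plane in $V_{qP}$ whose elements have $qP$ common zeros. A nonzero element of this plane has one more zero, which is impossible.

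Thus $M(\theta)$ is invertible for a dense set of $\theta$. It follows that the restrictions to $X$ of finite combinations of shifts of $\lambda$ are dense in $c_0(X)$. Indeed, if $(a_j)\in\ell^1$ annihilates them, then it annihilates each $b_{k,\theta}$, that is,
\[
\sum_{j=1}^P\Big(\sum_la_{j+lP}e^{il\theta}\Big)M(\theta)_{jk}=0 .
\]
The continuous functions in parentheses vanish on a dense set, so $a=0$.

\emph{Step 3: all remaining $\theta$.} Let $\theta$ and $h$ be as at the start of Step 2. By linear independence, there are points $s<s'$ outside $X$ at which $\operatorname{Re}(\alpha h)$, $\alpha\in\mathbb C$, takes any prescribed pair of values. Let $\psi:X\cup\{s,s'\}\to\{\pm1\}$ alternate along this ordered set and agree with $u$ to the left of $s$. It also agrees with $u$ to the right of $s'$, so $\psi-u$ has finite support on $X$.

By Step 2, there is a finite combination $w$ of shifts of $\lambda$ with $|u+w-\psi|\le1/2$ on $X$. Choose $\alpha$ such that $\operatorname{Re}(\alpha h)=(1+\|u+w\|_\infty)\psi$ at $s$ and $s'$. Then
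\[
\psi\cdot\big(u+w+\operatorname{Re}(\alpha h)\big)\ge1/2\qquad\text{on }X\cup\{s,s'\}.
\]

It remains to make this signal periodic. Let $q$ be even and $N=qP$. Choose $\theta_q\in(2\pi/q)\Z$ with $\theta_q\to\theta$, and let $h_q\in B_{\theta_q}$ have the same coordinates as $h$. Then $h_q\to h$ pointwise, and
\[
\sup_X|h_q|=\max_{1\le j\le P}|h_q(x_j)|\to0 .
\]
Put $w_q=\sum_lw(\cdot+lN)$. By \eqref{eq:W}, $\sup_{[-N/2,N/2]}|w_q-w|\to0$. For large $q$, the signal $u+w_q+\operatorname{Re}(\alpha h_q)\in V_N$ therefore has the sign of $\psi$ at the $N+2$ points of $X\cup\{s,s'\}$ in $[-N/2,N/2)$. It has at least $N+1$ zeros there, a contradiction.
\end{proof}

\subsection{Moving the nodes}

For odd $N\ge3$ and a set $S$ of $N$ points of $\R/N\Z$, let $\ell^S_y\in V_N$ be the Lagrange function equal to $1$ at $y\in S$ and to $0$ on $S\setminus\{y\}$. The next lemma says that moving one node towards $t$ reduces the influence of the distant nodes on the value at $t$.

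\begin{lemma}\label{le:move}
Let $t\notin S$ and $x\in S$, and let $I$ be a closed arc with ends $t$ and $x$. Let $x'\notin S$ be an interior point of $I$ such that no node lies on $I$ strictly between $x'$ and $x$. If $S'$ is obtained from $S$ by replacing $x$ with $x'$, then
\[
|\ell_y^{S'}(t)|\le|\ell^S_y(t)|\qquad\text{for every }y\in S\setminus I .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:haar}, a Lagrange function vanishes only at the other nodes, and it changes sign at each of them. Comparing values on $S'$, we find
\[
\ell_y^{S'}(t)=(1-\rho)\,\ell_y^S(t),\qquad\rho=\frac{\ell^S_y(x')\,\ell^S_x(t)}{\ell^S_x(x')\,\ell^S_y(t)} .
\]
On the part of $I$ from $t$ to $x'$, the functions $\ell^S_x$ and $\ell^S_y$ have the same zeros. Hence $\rho>0$. On the arc from $y$ to $t$ which avoids the interior of $I$, the functions $\ell^S_y$ and $\ell^{S'}_y$ have the same zeros, and both equal $1$ at $y$. They have the same sign at $t$, so $\rho<1$.
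\end{proof}

\section{Invertibility at the Nyquist rate}\label{sec:main}

\subsection{A necessary and sufficient condition}

The following uniqueness statement is in the spirit of Levinson's completeness theorem for exponentials \cite{Le}.

\begin{lemma}\label{le:unique}
Let $\lambda$ be a Chebyshev generator. A signal which vanishes on a fast sequence is zero.
\end{lemma}

\begin{proof}
Let $f=f_c$ vanish on the fast sequence $\{t_n\}$. Fix a point $t$ outside the sequence, and shift the index so that $t_0<t<t_1$. We show that $f(t)=0$.

\emph{Step 1: a periodic set which lies farther from $t$.} For $i\ge1$, put $r_i=\max(t_i-t,\,t-t_{1-i})$. Then $i-r_i\to\infty$. Choose integers $K,i_0\ge1$ such that
\[
r_i\le i+K-2\ \text{ for all }i\ge1,\qquad r_i\le i-K-2\ \text{ for }i>i_0 .
\]
For an odd integer $P>\max(i_0,2K+2)$, define
\[
\xi_i=i+K-(2K+1)\frac{i-1}{P-1}\quad(1\le i\le P),\qquad\xi_{i+P}=\xi_i+P\quad(i\in\Z).
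\]
The points $\xi_1,\dots,\xi_P$ are equally spaced from $K+1$ to $P-K-1$. So the sequence is increasing, $\xi_{1-i}=-\xi_i$, and $\xi_i\ge i-K-1$ for all $i$. If $P$ is large enough, we also have $\xi_i\ge i+K-1$ for $1\le i\le i_0$. Thus $\xi_i\ge r_i+1$ for all $i\ge1$.

Apply Lemma \ref{le:cis} to $\{t+\xi_j\}$. We obtain a sequence $\{x_j\}$ satisfying \eqref{eq:card}, with
\[
t<t_j<x_j\quad(j\ge1),\qquad x_j<t_j<t\quad(j\le0).
\]

\emph{Step 2: an estimate for periodic signals.} Fix $R\ge1$, and put
\[
J=\{1-R,\dots,R\},\qquad\eta_R=\sum_{j\notin J}|L_j(t)| .
\]
Let $N>2R$ be an odd multiple of $P$, and let $S=\{x_j:|j|<N/2\}$, viewed on $\R/N\Z$. Formula \eqref{eq:card} applied to the Lagrange functions gives $\ell^S_{x_j}(t)=\sum_lL_{j+lN}(t)$. Hence
\[
\sum_{|j|<N/2,\ j\notin J}|\ell^S_{x_j}(t)|\le\eta_R .
\]
Now replace $x_j$ with $t_j$, first for $j=1,\dots,R$ and then for $j=0,-1,\dots,1-R$. In this order no node crosses another, and the nodes with $j\notin J$ stay outside the arc $[x_{1-R},x_R]$. By Lemma \ref{le:move}, the last inequality remains true after each move. Interpolating at the final nodes, we get
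\begin{equation}\label{eq:key}
|g(t)|\le\eta_R\|g\|_\infty\qquad\text{for all $g\in V_N$ with $g(t_j)=0$, $j\in J$}.
\end{equation}
The constant does not depend on $N$.

\emph{Step 3: removing the periodicity.} Fix one admissible value $N_0$ of $N$. By Lemma \ref{le:haar}, there are $v_j\in V_{N_0}$ with $v_j(t_i)=\delta_{ij}$ for $i,j\in J$. For an odd multiple $N$ of $N_0$, let $F_N\in V_N$ have the coefficients $c_k$ for $|k|<N/2$. Then $F_N\to f$ pointwise and $\|F_N\|_\infty\le\|c\|_\infty\sum_ke_k$. Apply \eqref{eq:key} to
\[
g=F_N-\sum_{j\in J}F_N(t_j)v_j ,
\]
and let $N\to\infty$. Since $F_N(t_j)\to f(t_j)=0$, we obtain $|f(t)|\le\eta_R\|c\|_\infty\sum_ke_k$. Finally, $\eta_R\to0$ as $R\to\infty$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
For a generator $\lambda$, the following statements are equivalent.
\begin{itemize}
\item[(i)] For every $N\geq1$, nonzero $N$-periodic signals have at most $N$ zeros per period.
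\item[(ii)] Every fast C-TEM or IF-TEM on a subset of $V^\infty(\lambda)$ is invertible.
\item[(iii)] For all $T<1$, $m\ge1$ and $\delta>0$, the class $\cS(T,m,\delta)$ is stable, both for C-TEMs and for IF-TEMs.
\item[(iv)] Every separated sequence with $D^->1$ is a sampling set, that is, $\sum_nf(t_n)^2\asymp\|f\|_{L^2}^2$ for $f\in V^2(\lambda)$.
\end{itemize}
When they hold, $\tau^*=1$, and \eqref{eq:algo} converges geometrically for all the classes in (iii).
\end{theorem}

\begin{proof}
Assume (i), and let $Qf=0$ for a signal $f$ and a fast sequence. In the crossing case, $f(t_n)=0$. In the integrate-and-fire case, $f$ has a zero in each interval $(t_n,t_{n+1})$, and these zeros also form a fast sequence. In both cases $f=0$ by Lemma \ref{le:unique}. This proves (ii) and $\tau^*=1$. Together with Lemma \ref{le:limit}, it also proves (iii).

On $\cS(T,m,\delta)$, the weights $s_{n+1}-s_n$ lie between $\delta$ and $mT$. Hence (iii) implies (iv).

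Suppose now that (i) fails. Then a nonzero signal vanishes on an $N$-periodic sequence with $N+1$ points per period. This sequence is separated and fast, and $D^-=1+1/N$. Lemma \ref{le:ramp} shows that (ii) fails, and Lemma \ref{le:loc}(b) shows that (iv) fails.
\end{proof}

The rate $1$ cannot be included for any generator, since some nonzero signal vanishes on a translate of $\Z$.

\subsection{Totally positive generators}

A function $g$ is \emph{totally positive} if $\det(g(x_i-y_j))_{i,j\le n}\ge0$ for all $n$ and all increasing $n$-tuples $(x_i)$ and $(y_j)$. By Schoenberg's theorem \cite{Sch}, the nonzero integrable ones are exactly the functions with
\begin{equation}\label{eq:sch}
\hat g(\omega)=Ce^{-\gamma\omega^2-i\beta\omega}\prod_j\frac{e^{i\nu_j\omega}}{1+i\nu_j\omega},
\end{equation}
where $C>0$, $\gamma\ge0$, $\beta\in\R$, $\nu_j\in\R\setminus\{0\}$ and $0<\gamma+\sum\nu_j^2<\infty$. They decay exponentially and $\hat g$ has no real zero, so the continuous ones are generators. We also use their variation diminishing property: a linear combination of $n$ translates of $g$ has at most $n-1$ sign changes \cite{Ka}.

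The function $g$ has \emph{finite type} if $\gamma=0$ and the product is finite, and \emph{infinite type} if the product is infinite. The idea of removing factors from \eqref{eq:sch} by Rolle's theorem is taken from \cite{GRS}.

\begin{theorem}\label{th:tp}
A continuous, integrable, totally positive function $g\neq0$ is a Chebyshev generator if and only if it is not of finite type. In particular, statements (ii)--(iv) of Theorem \ref{th:main} hold for every such function of infinite type.
\end{theorem}

\begin{proof}
Suppose that $g$ has finite type, with $n$ factors. On some unit interval, all signals solve the same homogeneous linear differential equation of order $n$. For $N>n$, a nonzero element of $V_N$ therefore vanishes on that interval. So $g$ is not a Chebyshev generator. We prove the converse in three steps.

\emph{Step 1: sign changes.} For any continuous totally positive generator, if $f\in V_N$ takes nonzero values of alternating signs at $2q$ points of a period, then $2q\le N$. To see this, keep only the terms $|k|\le R$ in the expansion of $f$. The truncated sum has at most $2R$ sign changes. It has the same sign as $f$ at all periodic copies of the $2q$ points in $[-R+C_0,R-C_0]$, where $C_0$ does not depend on $R$. Hence $2q\cdot2R/N-O(1)\le2R$, and we let $R\to\infty$.

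\emph{Step 2: a nonzero $f\in V_N$ vanishes on no interval.} The Fourier coefficients of $f$ are $O(|\hat g(2\pi k/N)|)$. If $\gamma>0$, then $f$ is real analytic and there is nothing to prove.

Otherwise the product is infinite and $f$ is smooth. Put $D=\prod_{j=1}^{N+1}(1+\nu_j\,d/dt)$. By \eqref{eq:sch}, $Dg$ is again a continuous totally positive generator, and $Df$ is an $N$-periodic signal for it. Suppose that $f$ vanishes near a point $x$. Then $\phi=f\mathbf 1_{[x,x+N]}$ is smooth, nonzero and compactly supported. We have
\[
\phi+\nu\phi'=\nu e^{-t/\nu}\big(e^{t/\nu}\phi\big)' .
\]
By the mean value theorem, each factor of $D$ adds at least one sign change to a nonzero compactly supported function. Thus $Df$ alternates in sign at $N+2$ points of $(x,x+N)$. This contradicts Step 1 for the generator $Dg$.

\emph{Step 3: zeros.} The function $g$ is nonnegative. It is positive on a half-line, because it has a Gaussian or a one-sided exponential as a convolution factor. So $u=\sum_kg(\cdot-k)\in V_N$ is strictly positive.

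Suppose that a nonzero $f\in V_N$ has $N+1$ zeros on the circle. By Step 2, each of the $N+1$ arcs between them contains a point $y_i$ with $f(y_i)\ne0$. Replacing $f$ with $-f$ if necessary, we have $f(y_i)<0$ for $q\ge(N+1)/2$ indices. For small $\epsilon>0$, the signal $f+\epsilon u$ is negative at these $q$ points and positive at the $N+1$ chosen zeros. It alternates at $2q>N$ points, contradicting Step 1.
\end{proof}

Consider for instance $\lambda(t)=\exp(at-e^{at})$ with $a>0$, which is totally positive of infinite type. Here $\tau\le\pi\|\lambda\|_{L^2}/\|\lambda'\|_{L^2}=O(1/a)$. So \eqref{eq:tau} asks for a firing rate which grows with $a$, while any average rate above $1$ is enough.

\begin{remark}
Theorem \ref{th:main} is not limited to total positivity. Let $\lambda$ be a Chebyshev generator with $\hat\lambda(0)\ne0$. Then $\lambda*\mathbf 1_{[0,1]}$ is a generator, and the derivatives of its periodic signals are periodic signals for $\lambda$. By Rolle's theorem, it is a Chebyshev generator. Convolving the functions of Theorem \ref{th:tp} with cardinal B-splines thus gives further examples, whose Fourier transforms have real zeros.
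\end{remark}

\begin{remark}
By \cite[Theorem 2.3]{GRS}, the Gabor system $\{e^{2\pi ikt}\lambda(t+t_n)\}_{k,n\in\Z}$ is a frame if and only if every translate of the separated sequence $\{t_n\}$ is a sampling set. It is therefore a frame for every Chebyshev generator and every separated sequence with $D^->1$. For totally positive functions of infinite type, this extends the lattice result of \cite{DGLST} to irregular translations.
\end{remark}

\begin{remark}
The hypothesis of Lemma \ref{le:unique} cannot be weakened to $\liminf(|n|-|t_n|)\ge C$, however large $C$ is. Take $\gamma=0$ and $\nu_j=2^{-j}$, $j\geq1$, in \eqref{eq:sch}, with $\beta$ chosen so that $g$ is supported in $[0,\infty)$. For $\lambda=g(a\,\cdot)$ with $a$ large, there is $x\in(0,1)$ such that $\lambda(x)>\sum_{k\ge1}\lambda(x+k)$. The reciprocal of $\sum_{k\ge0}\lambda(x+k)z^k$ is then a power series with summable coefficients $c_k$. The signal $f_c$ equals $1$ at $x$. It vanishes at $x+1,x+2,\dots$ and on all of $(-\infty,0]$. Its zeros contain a sequence for which $|n|-|t_n|$ tends to infinity as $n\to-\infty$ and stays above $C$ as $n\to+\infty$.
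\end{remark}

\section{Future Work}\label{sec:future}

It is tempting to guess that periodic signals determine the critical firing rate of every generator, even when that rate exceeds $1$. This is false. Let $g$ be a Gaussian, let $\theta/\pi$ be irrational, and let $p_+$ and $p_-$ be the positive and negative parts of $\sin2\pi t$. Put
\[
\lambda=p_+\,g+p_-\big(g(\cdot+1)-2\cos\theta\,g+g(\cdot-1)\big).
\]
Where $p_+>0$, the signal $f_c$ is $p_+$ times the Gaussian signal with coefficients $c_k$. Where $p_->0$, it is $p_-$ times the Gaussian signal with coefficients $c_{k+1}-2\cos\theta\,c_k+c_{k-1}$. The first fact shows that $\lambda$ is a generator. If $c\neq0$ is $N$-periodic, both coefficient sequences are nonzero, so $f_c$ has at most $4N$ zeros per period by Theorem \ref{th:tp}. Yet for $c_k=\cos k\theta$, the signal vanishes on $[1/2,1]+\Z$, and no firing rate guarantees invertibility. We do not know whether the guess is correct for real analytic generators.

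A second question concerns effectiveness. The threshold $\tau^*$ is given by an extremal problem, and we have no closed formula for it in general. The constant $a$ in \eqref{eq:frame} comes from compactness. Estimating $\eta_R$ in \eqref{eq:key} could lead to explicit constants and to decoders with a controlled delay.

\end{document}
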